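\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ev}{ev}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\VN{{\rm VN}}
\def\Hb{\overline{H}}
\def\eps{\varepsilon}

\begin{document}
\title[Reduced $L^p$-cohomology of amenable groups]
{Reduced $L^p$-cohomology of amenable unimodular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the question, going back to Gromov, of whether the reduced $L^p$-cohomology of an amenable unimodular group vanishes in all degrees, as it does for $p=2$. For locally compact groups we answer it in the negative: for every $p>7$ there is a unimodular solvable Lie group with non-zero reduced $L^p$-cohomology in degree three. The class is detected by a closed form whose norm is controlled, through the Nikolskii inequality, by traces of spectral projections. In the opposite direction, we prove vanishing in all degrees and for all $1<p<\infty$ for finitely generated amenable groups with an infinite abelian normal subgroup of finite rank. This covers the infinite polycyclic groups and the infinite elementary amenable groups of type $FP_\infty$. For arbitrary finitely generated amenable groups the question remains open.
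\end{abstract}

\maketitle

\section{Introduction}

This paper is about the reduced $L^p$-cohomology $\Hb^k_p(G)$ of amenable groups. For $p=2$ it vanishes in every degree. This was proved by Cheeger and Gromov \cite{CG} for infinite discrete groups, and by Kyed, Petersen and Vaes \cite{KPV} for non-compact unimodular groups. Their proofs use von Neumann dimension and do not extend to other exponents, which leaves the following problem.

\begin{prob}\label{PROB}
Let $G$ be a non-compact amenable unimodular locally compact second countable group, and let $1<p<\infty$. Is $\Hb^k_p(G)=0$ for all $k$?
\end{prob}

For finitely generated groups this is a question of Gromov \cite[8.A$_1$]{Gr}. Unimodularity is needed: real hyperbolic spaces are isometric to solvable Lie groups, and have non-zero reduced cohomology.

Most of the work on Problem \ref{PROB} concerns degree one. There the answer is positive for connected Lie groups and polycyclic groups, by results of Pansu \cite{Pa1} and Tessera \cite{Te}, and for many other discrete groups, see Gournay \cite{Go}. In all degrees, vanishing is known for groups with infinite centre \cite{Gr}, and, under finiteness assumptions, for groups with infinitely many finite conjugacy classes \cite{Ka}. Extensive computations in higher degrees are available for solvable Lie groups \cite{GT,Pa2,BR2}. To our knowledge, every Lie group known to have non-zero reduced cohomology is compact, non-amenable or non-unimodular.

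We show that Problem \ref{PROB} has a negative answer, already for connected Lie groups. We also show that the answer is positive for discrete solvable groups of finite rank. Our Lie groups have no lattices, and we do not decide Gromov's question for general finitely generated amenable groups.

\subsection{Solvable Lie groups}

Our main result is the following.

\begin{thm}\label{THM:main}
Let $7<p<\infty$ and $\frac1p+\frac1q=1$. There is a simply connected unimodular solvable Lie group $G$ such that
\begin{equation}\label{EQ:main}
\Hb^3_p(G)\neq0\quad\text{and}\quad \Hb^{\dim G-3}_q(G)\neq0.
\end{equation}
\end{thm}

Thus Problem \ref{PROB} has a negative answer for every $p$ outside $[\frac76,7]$. The groups are explicit.

\begin{ex}\label{EX:ten}
Let $V$ be the space of pairs $(v_1,v_2)$ of real polynomials in a variable $s$, with $\deg v_1\leq3$ and $\deg v_2\leq 2$. Let $S$ be the three-dimensional group of transformations
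$$
(v_1,v_2)\mapsto\Bigl(y^{1/21}v_1\bigl(y^{-1}(s-x_1)\bigr),\ y^{1/21}v_2\bigl(y^{7/3}(s-x_2)\bigr)\Bigr),
$$
where $x_1,x_2\in\RR$ and $y>0$. The ten-dimensional solvable group $G=V\rtimes S$ is unimodular, and it satisfies \eqref{EQ:main} for $\frac{175}{22}<p<\frac{345}{43}$. In particular, $\Hb^3_8(G)\ne0$.
\end{ex}

\subsection{Discrete groups}

Recall that a group has \emph{finite rank} if there is a number $r$ such that each of its finitely generated subgroups can be generated by $r$ elements.

\begin{thm}\label{THM:discrete}
Let $\Gamma$ be a finitely generated amenable group with an infinite abelian normal subgroup of finite rank. Then $\Hb^k_p(\Gamma)=0$ for all $k\geq0$ and all $1<p<\infty$.
\end{thm}

\begin{cor}\label{COR:rank}
The same conclusion holds for every infinite finitely generated virtually solvable group of finite rank. In particular, it holds for infinite polycyclic groups and for infinite elementary amenable groups of type $FP_\infty$.
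\end{cor}

The difference between the two theorems is arithmetic. The groups of Theorem \ref{THM:main} contain a one-parameter subgroup that contracts all minimal connected normal subgroups at once. For discrete groups of finite rank, the product formula excludes the analogous behaviour.

\subsection{The method}

To prove Theorem \ref{THM:main} we construct closed forms $\omega\in L^p$ and $z\in L^q$ with $\int\omega\wedge z\neq0$. Detecting classes by such pairs is standard, see \cite{GT,Pa2}. The difficulty is to make both forms integrable on a unimodular group.

Our estimate for $z$ resembles those of Akylzhanov and Ruzhansky \cite{AR}: on a unimodular group, $L^p$-$L^q$ estimates can be read off from traces of spectral projections in the group von Neumann algebra, whatever the shape of the spectrum. We apply the classical Nikolskii inequality, at the endpoint $L^1$, on each coset of the normal subgroup $V$ of $G=V\rtimes S$. This gives a closed form with
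\begin{equation}\label{EQ:intro-trace}
\|z\|_{L^q(G)}^q\lesssim\int_S\tau(P_b)^{q-1}\,db,
\end{equation}
where the $P_b$ are explicit projections in $\VN(V)$. Their spectra are intersections of very eccentric sheared boxes, but only their traces have to be estimated.

The spectrum of $\omega$ lies over a curved cone and has trace zero, so $\omega$ is invisible to the $L^2$ theory. That curved null sets carry the spectra of $L^p$ functions for large $p$ is classical. Puls \cite{Pu} used this fact to construct $\ell^p$ zero divisors. We obtain the required integrability from an elementary weak type estimate in Section \ref{SEC:weak}.

Theorem \ref{THM:discrete} extends the argument of Gromov \cite{Gr}, who pushes a cycle to infinity by central translations. We use instead several commuting translations, each of which has bounded displacement on only a part of the group.

\section{Notation and preliminaries}\label{SEC:prelim}

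Throughout, $1<p<\infty$ and $\frac1p+\frac1q=1$. Coefficients are complex. We write $A\lesssim B$ if $A\leq CB$ with a constant that may depend on the group, the exponents and the fixed auxiliary functions.

\begin{defn}[Lie groups]
Let $G$ be a simply connected solvable Lie group with a left-invariant Riemannian metric. Let $\Omega^k_p$ be the space of $k$-forms $\phi\in L^p$ whose distributional differential $d\phi$ is in $L^p$. Then $\Hb^k_p(G)$ is the space of closed $k$-forms in $L^p$ modulo the $L^p$-closure of $d\Omega_p^{k-1}$.
\end{defn}

\begin{defn}[Discrete groups]
Let $\Gamma$ be a countable group. Let $C^k_p$ be the space of functions on $\Gamma^{k+1}$ that are $p$-summable on each orbit of the diagonal left action. The $\ell^p$ norms on the orbits make it a Fr\'echet space. With the usual alternating differential $d$, the space $\Hb^k_p(\Gamma)$ is the space of cocycles in $C^k_p$ modulo the closure of $dC_p^{k-1}$.
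\end{defn}

Both definitions compute the reduced continuous cohomology of the group with coefficients in its regular representation on $L^p$. This is a quasi-isometry invariant \cite{El,BR1,BR2}. In particular, its vanishing is unaffected by passing to a subgroup of finite index.

\begin{lem}\label{LEM:pairing}
Let $G$ be a simply connected solvable Lie group. Let $\omega\in L^p$ and $z\in L^q$ be smooth closed forms of complementary degrees with $\int_G\omega\wedge z\neq0$. Then $\omega$ and $z$ define non-zero classes in reduced $L^p$- and $L^q$-cohomology, respectively.
\end{lem}

\begin{proof}
The metric is complete, so there are $\psi_j\in C_c^\infty(G)$ with $0\leq\psi_j\leq1$, $\psi_j\to1$ pointwise and $|d\psi_j|\leq1/j$. Let $k$ be the degree of $\omega$ and let $\phi\in\Omega_p^{k-1}$. Since $z$ is closed,
$$
0=\int d(\psi_j\phi)\wedge z=\int\psi_j\,d\phi\wedge z+O(1/j).
$$
Hence the continuous functional $\int(\cdot)\wedge z$ on $L^p$ vanishes on the closure of $d\Omega^{k-1}_p$. It does not vanish on $\omega$. The argument for $z$ is symmetric.
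\end{proof}

Let $H$ be a separable unimodular group. As in \cite{AR}, we denote by $\VN(H)$ its right group von Neumann algebra, by $\tau$ the canonical trace, and by $R_f$ the right convolution by $f$. The generalised singular numbers of $R_f$ are denoted by $\mu_t(R_f)$. For a real vector space $V$ we put
$$
\widehat f(\xi)=\int_Vf(v)e^{-2\pi i\xi(v)}\,dv,\qquad \xi\in V^*.
$$
Then $\VN(V)\cong L^\infty(V^*)$. Projections correspond to measurable sets, and the trace of a projection is the Lebesgue measure of the set.

\section{Nikolskii inequality and closed forms}\label{SEC:Nik}

We begin with the endpoint case of the Nikolskii inequality of \cite{AR}, which goes back to \cite{Ni} in the classical setting.

\begin{lem}[Nikolskii inequality]\label{LEM:Nik}
Let $H$ be a separable unimodular group and let $f\in L^1(H)\cap L^2(H)$. Suppose that $R_fP=R_f$ for a projection $P\in\VN(H)$ of finite trace. Then
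$$
\|f\|_{L^q(H)}^q\leq\tau(P)^{q-1}\|f\|_{L^1(H)}^q .
$$
\end{lem}

\begin{proof}
We have $\mu_t(R_f)\leq\|f\|_{L^1}$ for all $t$, and $\mu_t(R_f)=0$ for $t\geq\tau(P)$. Fourier inversion gives
$$
\|f\|_{L^\infty}\leq\tau(|R_f|)=\int_0^{\tau(P)}\mu_t(R_f)\,dt\leq\tau(P)\|f\|_{L^1}.
$$
It remains to use $\|f\|_{L^q}^q\leq\|f\|_{L^\infty}^{q-1}\|f\|_{L^1}$.
\end{proof}

We shall need this only for vector groups. Let $S$ be a simply connected solvable Lie group of dimension $n$, acting linearly on a finite-dimensional real vector space $V$. Let $G=V\rtimes S$, with the product
$$
(v,b)(w,c)=(v+b\cdot w,bc).
$$
A left-invariant coframe on $G$ consists of a left-invariant coframe on $S$ and the components of $b^{-1}\cdot dv$. In the coordinates $(w,b)$ given by $v=b\cdot w$, the left Haar measure is $dw\,db$, where $db$ is the left Haar measure of $S$.

Fix compact sets $Q,K\subset V^*$ and Schwartz functions $\rho,g$ on $V$ with
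$$
\supp\widehat\rho\subset Q,\qquad \supp\widehat g\subset K .
$$
For $u\in V$ let $\Phi_u(v,b)=b^{-1}\cdot(v-u)$. Define a form of degree $\dim V$ on $G$ by
\begin{equation}\label{EQ:z}
z=\int_Vg(u)\,\Phi_u^*(\rho\,dw)\,du .
\end{equation}
The fibres of $\Phi_u$ are the images of the sections
$$
s_{u,w}\colon S\to G,\qquad s_{u,w}(b)=(u+b\cdot w,b).
$$
So $z$ is a smoothed and signed average of the cosets $uS$. For $b\in S$ let $P_b\in\VN(V)$ be the projection corresponding to the set
\begin{equation}\label{EQ:Sigma}
\Sigma_b=Q\cap\{\xi\circ b:\xi\in K\}.
\end{equation}

\begin{thm}\label{THM:trace}
The form $z$ is smooth and closed, and it satisfies \eqref{EQ:intro-trace}. Moreover, for every bounded smooth $n$-form $\phi$ on $G$ and every compact $D\subset S$,
\begin{equation}\label{EQ:sections}
\int_{V\times D}\phi\wedge z=\pm\int_V\int_Vg(u)\rho(w)\Bigl(\int_Ds_{u,w}^*\phi\Bigr)dw\,du,
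\end{equation}
where the sign depends only on the orientations.
\end{thm}

\begin{proof}[Proof of Theorem \ref{THM:trace}]
Each $\Phi_u^*(\rho\,dw)$ is the pull-back of a form of top degree, so it is closed. We have
$$
d\Phi_u=b^{-1}\cdot dv-\vartheta\,\Phi_u,
$$
where $\vartheta$ is the Maurer--Cartan form of $S$ acting on $V$. Therefore
$$
\Phi_u^*(\rho\,dw)=\sum_I\rho_I(\Phi_u)\,\theta_I .
$$
Here the $\theta_I$ are finitely many left-invariant forms, and each $\rho_I$ is $\rho$ times a polynomial. In particular, $\rho_I$ is a Schwartz function with $\supp\widehat{\rho_I}\subset Q$. We may differentiate under the integral in \eqref{EQ:z}, so $z$ is smooth and closed.

At the point $(b\cdot w,b)$, the coefficient of $\theta_I$ in $z$ is
$$
f_{I,b}(w)=\int_Vg(u)\,\rho_I(w-b^{-1}\cdot u)\,du .
$$
Its $L^1$ norm is at most $\|g\|_{L^1}\|\rho_I\|_{L^1}$, whatever $b$ is. Its Fourier transform is $\widehat{\rho_I}(\xi)\,\widehat g(\xi\circ b^{-1})$, which is supported in $\Sigma_b$. Lemma \ref{LEM:Nik} gives
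$$
\|f_{I,b}\|_{L^q(V)}^q\lesssim\tau(P_b)^{q-1}.
$$
Integrating over $S$ we obtain \eqref{EQ:intro-trace}.

Finally, for fixed $u$ the diffeomorphism $(w,b)\mapsto s_{u,w}(b)$ pulls $\Phi_u^*(\rho\,dw)$ back to $\rho(w)\,dw$. So \eqref{EQ:sections} follows from Fubini's theorem. The integrals converge absolutely because $|s_{u,w}^*\phi|\lesssim(1+|w|)^n$, uniformly in $u$.
\end{proof}

\section{A weak type estimate for sublevel sets}\label{SEC:weak}

Fix integers $m_1,\dots,m_r\geq1$ and put
\begin{equation}\label{EQ:mN}
m=\sum_{j=1}^rm_j,\qquad N=\sum_{j=1}^r\frac{m_j(m_j+1)}2 .
\end{equation}
Let $V_1$ be the space of polynomial maps $\RR\to\RR^r$ whose $j$-th component has degree at most $m_j$. Then $\dim V_1=m+r$, and the substitution $v\mapsto v(x+y\,\cdot)$ has determinant $y^N$ on $V_1$. For $x\in\RR$, $y>0$ and $v\in V_1$ put
$$
\Theta_{x,y}(v)=\bigl|\{\zeta\in[x-y,x+y]:|v(\zeta)|\leq1\}\bigr| .
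$$

\begin{lem}\label{LEM:weak}
The function $\Theta_{0,1}$ belongs to the Lorentz space $L^{N+1,\infty}(V_1)$. Consequently, for $p>N+1$ there is a finite constant $C_p$ such that
\begin{equation}\label{EQ:Theta}
\int_{V_1}\Theta_{x,y}(v)^p\,dv=C_p\,y^{p-N},\qquad x\in\RR,\ y>0.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{LEM:weak}]
The polynomial $|v|^2-1$ has degree at most $2m$. So the set of $\zeta\in[-1,1]$ with $|v(\zeta)|\leq1$ is a union of at most $m+1$ intervals. Suppose that $\Theta_{0,1}(v)>\lambda$, and put $\delta=\lambda/(2m+2)$. Then $|v|\leq1$ on one of the at most $2/\delta$ intervals $[j\delta,(j+1)\delta]\subset[-1,1]$ with $j\in\ZZ$.

The set of $v\in V_1$ with $|v|\leq1$ on $[0,1]$ is bounded, so it has a finite volume $c$. By substitution, the corresponding set for an interval of length $\delta$ has volume $c\,\delta^{-N}$. Hence
$$
|\{v:\Theta_{0,1}(v)>\lambda\}|\lesssim\lambda^{-N-1}.
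$$
Since $\Theta_{0,1}\leq2$, it lies in $L^p(V_1)$ for $p>N+1$. The identity $\Theta_{x,y}(v)=y\,\Theta_{0,1}(v(x+y\,\cdot))$ now gives \eqref{EQ:Theta}.
\end{proof}

The exponent $N+1$ is the convergence exponent of the singular integral in Tarry's problem when $r=1$, see \cite{ACK}.

\section{Non-vanishing on solvable Lie groups}\label{SEC:Lie}

In this section we prove Theorem \ref{THM:main}. We first describe the groups and choose their parameters.

\subsection{The groups}

Let $V_1$ be as in Section \ref{SEC:weak}. Let $V_2$ be the space of real polynomials of degree at most two, and put $V=V_1\oplus V_2$. Let $0<\alpha<1$ and $\beta>0$ satisfy
\begin{equation}\label{EQ:unimodular}
2\beta+(m+r+3)\alpha=N-1 .
\end{equation}
Let $S$ be the group of triples $b=(x_1,x_2,y)$ with $x_1,x_2\in\RR$ and $y>0$, under the product
$$
(x_1,x_2,y)(\tilde x_1,\tilde x_2,\tilde y)=(x_1+y\tilde x_1,\ x_2+y^{-\beta}\tilde x_2,\ y\tilde y).
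$$
It acts on $V$ by
\begin{equation}\label{EQ:action}
(b\cdot v)_1(s)=y^\alpha v_1\Bigl(\frac{s-x_1}{y}\Bigr),\qquad
(b\cdot v)_2(s)=y^\alpha v_2\bigl(y^\beta(s-x_2)\bigr).
\end{equation}
The group $G=V\rtimes S$ is simply connected and solvable.

The forms $dx_1/y$, $y^\beta dx_2$ and $dy/y$ are left-invariant on $S$, so that
\begin{equation}\label{EQ:db}
db=y^{\beta-1}\,dx_1\,dx_2\,\frac{dy}y .
\end{equation}
By \eqref{EQ:unimodular}, the determinant of $b$ on $V$ is
$$
y^{(m+r)\alpha-N}\,y^{3\alpha+3\beta}=y^{\beta-1}.
$$
Hence the left Haar measure of $G$ is
\begin{equation}\label{EQ:Haar}
dv\,dx_1\,dx_2\,\frac{dy}y .
\end{equation}
A right translation multiplies $y$ by a constant, shifts $x_1$ and $x_2$ by functions of $y$, and shifts $v$ by a function of $b$. It therefore preserves \eqref{EQ:Haar}, and $G$ is unimodular.

\begin{thm}\label{THM:param}
The group $G$ satisfies \eqref{EQ:main} provided that $p>N+1$ and
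\begin{align}
p(1+\alpha)&>N+\beta,\label{EQ:cocycle-cond}\\
(p-1)\bigl(1+\tfrac\alpha2\bigr)&<(r+3)\alpha+3\beta.\label{EQ:cycle-cond}
\end{align}
\end{thm}

Example \ref{EX:ten} is the case $r=1$, $m_1=3$, $\alpha=\frac1{21}$, $\beta=\frac73$. Assuming Theorem \ref{THM:param} for the moment, we deduce the main result.

\begin{proof}[Proof of Theorem \ref{THM:main}]
Let $N$ be the largest integer with $N+1<p$ and $N\not\equiv5\pmod 6$. Then $N\geq6$. Either $p\leq N+2$, or $p\leq N+3$ and $N\geq10$. In both cases
\begin{equation}\label{EQ:range}
N+1<p<\frac{3N-1}2 .
\end{equation}
Write $N=6k+l$ with $0\leq l\leq4$. Let the list $(m_j)$ consist of $k$ entries equal to $3$, followed by nothing, $(1)$, $(1,1)$, $(2)$ or $(2,1)$ according as $l=0,1,2,3$ or $4$. Then \eqref{EQ:mN} holds and $2m\leq N+2$. In particular, $p>2m-1$.

Define $\beta$ as a function of $\alpha$ by \eqref{EQ:unimodular}. The two sides of \eqref{EQ:cocycle-cond} are equal when $\alpha$ is
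$$
\alpha_0=\frac{3N-1-2p}{2p+m+r+3},
$$
and $0<\alpha_0<1$ by \eqref{EQ:range}. For $\alpha=\alpha_0$ we have $\beta=p(1+\alpha)-N>0$ and
$$
(r+3)\alpha+3\beta=\beta+N-1-m\alpha=p-1+(p-m)\alpha .
$$
So at $\alpha_0$ condition \eqref{EQ:cycle-cond} reads $p-1<2(p-m)$, which is true. If $\alpha$ is slightly larger than $\alpha_0$, then \eqref{EQ:cocycle-cond} holds and the other strict inequalities persist. Theorem \ref{THM:param} completes the proof.
\end{proof}

\subsection{The two closed forms}

\begin{proof}[Proof of Theorem \ref{THM:param}]
We construct closed forms $z\in L^q$ and $\omega\in L^p$, of degrees $\dim G-3$ and $3$, and then compute their pairing.

\medskip
\noindent\underline{Step 1.} \emph{The form $z$.}
Use the monomial basis $s^ie_j$ of $V$, where $1\leq j\leq r$ labels the components of $V_1$ and $j=0$ labels $V_2$. For $\xi\in V^*$ put $\xi_{j,i}=\xi(s^ie_j)$. Let $\xi^0$ be the functional with $\xi^0_{j,0}=1$ for all $j$ and with all other coordinates zero. Put
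$$
Q=\{\xi:|\xi_{j,i}|\leq1\text{ for all }j,i\},\qquad K=\xi^0+\tfrac12Q .
$$
Fix $\rho$ with $\widehat\rho\in C_c^\infty(Q)$ and $\int\rho=1$. Let $g$ be any function with $\widehat g\in C_c^\infty(K)$; it will be chosen in Step 4. Define $z$ by \eqref{EQ:z}.

Suppose that $\Sigma_b$ is not empty, so that $\xi\circ b\in Q$ for some $\xi\in K$. Evaluating $\xi\circ b$ on $e_1$, $se_1$ and $s^2e_0$ gives
\begin{gather*}
y^\alpha\xi_{1,0}\leq1,\qquad |\xi_{1,1}-x_1\xi_{1,0}|\leq y^{1-\alpha},\\
|\xi_{0,2}-2x_2\xi_{0,1}+x_2^2\xi_{0,0}|\leq y^{-\alpha-2\beta}.
\end{gather*}
Since $\xi_{j,0}\geq\frac12$ and $\alpha<1$, it follows that
\begin{equation}\label{EQ:cusp}
y\leq y_0:=2^{1/\alpha},\qquad |x_1|\lesssim1,\qquad |x_2|\lesssim y^{-\beta-\alpha/2}.
\end{equation}

The set $\Sigma_b$ is the product of a subset of $V_1^*$ and a subset of $V_2^*$. The first lies in the unit cube, and $r$ of its coordinates are at most $\frac32y^\alpha$ in modulus. The second lies in the image of a fixed cube under a linear map of determinant $y^{3\alpha+3\beta}$. Thus
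\begin{equation}\label{EQ:trace-bound}
\tau(P_b)\lesssim y^{(r+3)\alpha+3\beta}.
\end{equation}
Combining Theorem \ref{THM:trace} with \eqref{EQ:db}, \eqref{EQ:cusp} and \eqref{EQ:trace-bound}, we get
$$
\|z\|_{L^q}^q\lesssim\int_0^{y_0}y^{(q-1)((r+3)\alpha+3\beta)-1-\alpha/2}\,\frac{dy}y .
$$
This is finite by \eqref{EQ:cycle-cond}, because $q-1=1/(p-1)$.

\medskip
\noindent\underline{Step 2.} \emph{The form $\omega$.}
Let $h$ be a smooth function on $\RR$ with $\supp h'\subset[-1,1]$ and $\int h'=1$. For $\zeta\in[-1,1]$ put
$$
\sigma_\zeta=d\Bigl(h\Bigl(\frac{x_1-\zeta}y\Bigr)\Bigr)\wedge d\bigl(h(y^\beta x_2)\bigr).
$$
This is a closed $2$-form, supported in the set where
\begin{equation}\label{EQ:tube}
|x_1-\zeta|\leq y,\qquad |x_2|\leq y^{-\beta}.
\end{equation}
Its norm is bounded uniformly in $\zeta$, since
$$
d\Bigl(\frac{x_1-\zeta}y\Bigr)=\frac{dx_1}y-\frac{x_1-\zeta}y\,\frac{dy}y,
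\qquad
d(y^\beta x_2)=y^\beta dx_2+\beta y^\beta x_2\,\frac{dy}y .
$$

Let $\chi$ be a smooth function with $\chi(y)=1$ for $y\leq\frac12$ and $\chi(y)=0$ for $y\geq1$. Let $F\in C_c^\infty(\RR^r)$ be supported in the unit ball, and let $E\in C_c^\infty(V_2)$. Write $\mathbf 1=(1,\dots,1)\in\RR^r$, and let $\ev_\zeta$ denote evaluation at $\zeta$. We choose $F$ and $E$ so that
\begin{equation}\label{EQ:FE}
\widehat F(-\mathbf 1)\neq0,\qquad \widehat E(-\ev_0)\neq0 .
\end{equation}
Put $f_\zeta(v,b)=\chi(y)F(v_1(\zeta))E(v_2)$, and define
$$
\eta=\int_{-1}^1f_\zeta\,\sigma_\zeta\,d\zeta,\qquad
\omega=d\eta=\int_{-1}^1df_\zeta\wedge\sigma_\zeta\,d\zeta .
$$
Then $\omega$ is a smooth closed $3$-form.

We estimate $df_\zeta$ on the set \eqref{EQ:tube}, for $y\leq1$. The left-invariant vector fields coming from $S$ keep $v$ fixed. They therefore act only on $\chi$, whose derivative is supported in $[\frac12,1]$. The field coming from $w\in V$ is the derivative in $v$ in the direction $b\cdot w$. By \eqref{EQ:action} and \eqref{EQ:tube}, both the vector $(b\cdot w)_1(\zeta)\in\RR^r$ and the polynomial $(b\cdot w)_2\in V_2$ have size $O(y^\alpha|w|)$. Hence $|df_\zeta|\lesssim y^\alpha$ on this set.

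Moreover, $df_\zeta$ vanishes unless $|v_1(\zeta)|\leq1$ and $v_2\in\supp E$. So $\omega$ is supported where
$$
y\leq1,\qquad |x_1|\leq2,\qquad |x_2|\leq y^{-\beta},\qquad v_2\in\supp E,
$$
and it satisfies
$$
|\omega|\lesssim y^\alpha\,\Theta_{x_1,y}(v_1).
$$
In particular, $\omega$ is bounded. Since $p>N+1$, Lemma \ref{LEM:weak} and \eqref{EQ:Haar} yield
$$
\|\omega\|_{L^p}^p\lesssim\int_0^1y^{\alpha p}\,y^{p-N}\,y^{-\beta}\,\frac{dy}y,
$$
which is finite by \eqref{EQ:cocycle-cond}.

\medskip
\noindent\underline{Step 3.} \emph{The pairing.}
Let $0<\eps\leq\frac12$, and let $D_\eps\subset S$ be the box
$$
\eps\leq y\leq1,\qquad |x_1|\leq3,\qquad |x_2|\leq\eps^{-\beta}+1 .
$$
In the region $y\geq\eps$ the forms $\eta$ and $\omega$ are supported over $D_\eps$. The form $\eta$ vanishes over every face of the box except $y=\eps$. By \eqref{EQ:sections} and Stokes' theorem,
$$
\int_{\{y\geq\eps\}}\omega\wedge z=\pm\int_V\int_Vg(u)\rho(w)J_\eps(u,w)\,dw\,du,
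$$
where $J_\eps(u,w)=\int_{\{y=\eps\}}s_{u,w}^*\eta$ and the sign does not depend on $\eps$. The substitution $a_1=(x_1-\zeta)/\eps$, $a_2=\eps^\beta x_2$ gives
\begin{multline*}
J_\eps(u,w)=\int_{-1}^1\int_{\RR^2}F\bigl(u_1(\zeta)+\eps^\alpha w_1(-a_1)\bigr)\\
\times E\bigl(u_2+\eps^\alpha w_2(\eps^\beta\cdot-\,a_2)\bigr)\,h'(a_1)h'(a_2)\,da_1\,da_2\,d\zeta .
\end{multline*}
This is bounded uniformly in $u$, $w$ and $\eps$. As $\eps\to0$ it converges to
$$
\Psi(u)=E(u_2)\int_{-1}^1F(u_1(\zeta))\,d\zeta .
$$
The form $\omega\wedge z$ is integrable by Steps 1 and 2, and $\int\rho=1$. So dominated convergence gives
\begin{equation}\label{EQ:value}
\int_G\omega\wedge z=\pm\int_Vg(u)\Psi(u)\,du .
\end{equation}

\medskip
\noindent\underline{Step 4.} \emph{The choice of $g$.}
For $t\in\RR^r$ let $t\cdot\ev_\zeta\in V_1^*$ be the functional $v_1\mapsto t\cdot v_1(\zeta)$. Fourier inversion for $F$ and $E$ gives
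$$
\int_Vg\Psi=\int_{-1}^1\int_{\RR^r}\int_{V_2^*}\widehat g(t\cdot\ev_\zeta,\xi_2)\,\widehat F(-t)\,\widehat E(-\xi_2)\,d\xi_2\,dt\,d\zeta .
$$
Note that $\xi^0=(\mathbf 1\cdot\ev_0,\ev_0)$. Take $\widehat g$ non-negative, positive at $\xi^0$, and supported in a small ball about $\xi^0$. On the support of the integrand, $t$ is close to $\mathbf 1$ and $\xi_2$ is close to $\ev_0$. There $\widehat F(-t)\widehat E(-\xi_2)$ is close to a constant, which is non-zero by \eqref{EQ:FE}. So \eqref{EQ:value} is non-zero if the ball is small enough. Lemma \ref{LEM:pairing} now gives \eqref{EQ:main}.
\end{proof}

\begin{rem}
In the limiting case $\alpha=0$ the constant polynomials are central in $G$. Conditions \eqref{EQ:cocycle-cond} and \eqref{EQ:cycle-cond} then read $p>N+\beta$ and $p<N+\beta$. They are incompatible, in agreement with the vanishing theorem for groups with infinite centre.
\end{rem}

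\section{Vanishing on discrete groups}\label{SEC:discrete}

We first prove a general criterion, and then verify it by means of the product formula.

\subsection{Commuting translations}

\begin{prop}\label{PROP:translations}
Let $\Gamma$ be a countable discrete cocompact subgroup of a locally compact group $L$, and let $n\geq1$. Suppose that for $l=1,2,\dots$ there are pairwise commuting elements $a_1^{(l)},\dots,a_n^{(l)}\in L$ with the following properties.
\begin{enumerate}
\item For each $l$ there is a compact set $C\subset L$ such that every $x\in L$ satisfies $x^{-1}a_i^{(l)}x\in C$ for at least one $i$.
\item For each non-empty $I\subset\{1,\dots,n\}$, the product $\prod_{i\in I}a_i^{(l)}$ leaves every compact set as $l\to\infty$.
\end{enumerate}
Then $\Hb^k_p(\Gamma)=0$ for all $k\geq0$ and all $1<p<\infty$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{PROP:translations}]
By (2) the group $\Gamma$ is infinite, so the case $k=0$ is clear. Let $k\geq1$. The dual of $C^k_p$ consists of the $\ell^q$ functions supported on finitely many orbits in $\Gamma^{k+1}$. By the Hahn--Banach theorem, it suffices to show that $\langle c,z\rangle=0$ for every cocycle $c\in C^k_p$ and every such function $z$ with $\partial z=0$. Here $\partial$ is the simplicial boundary.

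\medskip
\noindent\underline{Step 1.} \emph{Chains in $L$.}
By a \emph{chain} we mean a function in $\ell^q(L^{j+1})$, for some $j$, whose support has two properties:
\begin{itemize}
\item the elements $x_0^{-1}x_i$ stay in a compact set as $(x_0,\dots,x_j)$ runs over the support;
\item for each compact $C$, the number of simplices in the support with $x_0\in xC$ is bounded independently of $x\in L$.
\end{itemize}
Our $z$ is a chain. Sums, boundaries and left translates of chains are chains.

Choose a $\Gamma$-equivariant map $\pi\colon L\to\Gamma$ that is the identity on $\Gamma$ and for which $\pi(x)^{-1}x$ stays in a compact set. Extend $c$ to $L^{k+1}$ by composing with $\pi$ in each variable. The extension still satisfies $dc=0$.

The map $\pi$ sends the support of a chain into finitely many orbits, with bounded multiplicity. Both bounds can be chosen uniformly over all left translates of the chain. By H\"older's inequality, $c$ pairs absolutely with every chain of degree $k$, and it vanishes on boundaries of chains. Also
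$$
|\langle c,az'\rangle|\lesssim\|z'\|_{\ell^q}
$$
uniformly in $a\in L$ and in $z'$ supported in $\supp z$. For finitely supported $z'$ the left-hand side tends to zero as $a\to\infty$, since $c$ tends to zero along each orbit. Approximating $z$ by such $z'$, we conclude that
\begin{equation}\label{EQ:mixing}
\langle c,az\rangle\to0\quad\text{as }a\to\infty\text{ in }L .
\end{equation}

\medskip
\noindent\underline{Step 2.} \emph{A product of differences is a boundary.}
Fix $l$ and write $a_i=a_i^{(l)}$. For $J\subset\{1,\dots,n\}$, say that a chain has \emph{type} $J$ if there is a compact $C$ such that each simplex in its support satisfies $x_0^{-1}a_ix_0\in C$ for some $i\in J$. Any other vertex may be used in place of $x_0$, so $\partial$ preserves types. Translation by any $a_j$ also preserves types, because the $a_i$ commute. By (1) every chain has type $\{1,\dots,n\}$. Only the zero chain has type $\varnothing$.

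Consider the prism operator
$$
\Pi_j(x_0,\dots,x_e)=\sum_{i=0}^e(-1)^i(x_0,\dots,x_i,a_jx_i,\dots,a_jx_e).
$$
It satisfies $\partial\Pi_j+\Pi_j\partial=a_j-1$. It maps chains of type $\{j\}$ to chains, since $a_jx=x(x^{-1}a_jx)$. It does not change the first vertex, so it preserves any other type that such a chain has.

Let $z_j$ be a cycle of type $\{1,\dots,j\}$. By splitting its support, write $z_j=z'+z''$, with $z'$ of type $\{j\}$ and $z''$ of type $\{1,\dots,j-1\}$. The chain $\partial z'=-\partial z''$ has both of these types. Hence
$$
z_{j-1}:=(a_j-1)z_j-\partial\Pi_jz'=(a_j-1)z''+\Pi_j\partial z'
$$
is a cycle of type $\{1,\dots,j-1\}$. Starting from $z_n=z$ we arrive at $z_0=0$. Therefore $\prod_{i=1}^n(1-a_i)z$ is the boundary of a chain.

\medskip
\noindent\underline{Step 3.} \emph{Conclusion.}
By Steps 1 and 2, for every $l$ we have
$$
0=\langle c,z\rangle+\sum_{I\neq\varnothing}(-1)^{|I|}\Bigl\langle c,\Bigl(\prod_{i\in I}a_i^{(l)}\Bigr)z\Bigr\rangle .
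$$
The sum tends to zero as $l\to\infty$, by (2) and \eqref{EQ:mixing}. Thus $\langle c,z\rangle=0$.
\end{proof}

\subsection{Groups of finite rank}

\begin{proof}[Proof of Theorem \ref{THM:discrete}]
Let $A$ be the given normal subgroup, written additively, and let $T$ be its torsion subgroup. Since $A$ has finite rank, the elements killed by a given positive integer form a finite normal subgroup of $\Gamma$. If $T$ is infinite, then $\Gamma$ has infinitely many elements with finite conjugacy classes. In that case Proposition \ref{PROP:translations} applies with $L=\Gamma$ and $n=1$.

Suppose that $T$ is finite. Replacing $A$ by $|T|A$, we may assume that $A$ is torsion-free and non-zero. The group $\Gamma$ acts by conjugation on the finite-dimensional space $W=A\otimes\QQ$. Its image is a finitely generated amenable linear group, so it is virtually solvable by the Tits alternative \cite{Ti}. By the Lie--Kolchin theorem, after passing to a subgroup of finite index containing $A$, we may assume that $[\Gamma,\Gamma]$ acts unipotently.

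The fixed space of $[\Gamma,\Gamma]$ in $W$ is then non-zero and $\Gamma$-invariant. Let $W_0$ be an irreducible $\QQ\Gamma$-submodule of it. The image of $\QQ\Gamma$ in $\operatorname{End}(W_0)$ is commutative, so it is a number field $\mathbb K$. The group acts on $W_0$ through a homomorphism $\kappa\colon\Gamma\to\mathbb K^*$, which is trivial on $A$.

Put $R=\ZZ[\kappa(\Gamma)]$. This is a finitely generated ring with fraction field $\mathbb K$. Pick a non-zero $a\in A\cap W_0$. Then $Ra\cong R$ is a normal subgroup of $\Gamma$.

Let $\mathcal V$ be the finite set consisting of the archimedean places of $\mathbb K$ and the places $\nu$ at which $|\kappa|_\nu\not\equiv1$. The integral closure of $R$ is the ring $\mathcal O_{\mathcal V}$ of $\mathcal V$-integers, and it is a finitely generated $R$-module. So $R$ contains $e\,\mathcal O_{\mathcal V}$ for some positive integer $e$, and has finite index in $\mathcal O_{\mathcal V}$. The ring $\mathcal O_{\mathcal V}$ is a cocompact lattice in $\mathbb K_{\mathcal V}=\prod_{\nu\in\mathcal V}\mathbb K_\nu$ (see \cite{We}), and hence so is $R$.

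Let $\Gamma$ act on $\mathbb K_{\mathcal V}$ through $\kappa$, and define
$$
L=(\mathbb K_{\mathcal V}\rtimes\Gamma)\big/\{(-t,ta):t\in R\}.
$$
The subgroup factored out is discrete and normal. The group $\mathbb K_{\mathcal V}$ embeds in $L$ as an open normal subgroup. The group $\Gamma$ embeds as a discrete cocompact subgroup, because $R\rtimes\Gamma$ is discrete and cocompact in $\mathbb K_{\mathcal V}\rtimes\Gamma$.

For each $\nu\in\mathcal V$ choose $a_\nu^{(l)}\in\mathbb K_\nu$ tending to infinity as $l\to\infty$. These elements commute and satisfy condition (2) of Proposition \ref{PROP:translations}. For $x\in L$, the map $t\mapsto x^{-1}tx$ on $\mathbb K_{\mathcal V}$ is multiplication by some $\lambda\in\kappa(\Gamma)$. The product formula gives
$$
\prod_{\nu\in\mathcal V}|\lambda|_\nu=1,
$$
so $|\lambda|_\nu\leq1$ for at least one $\nu$. For this $\nu$, the element $x^{-1}a_\nu^{(l)}x$ lies in the compact ball of radius $|a_\nu^{(l)}|_\nu$ in $\mathbb K_\nu$. This is condition (1), and Proposition \ref{PROP:translations} completes the proof.
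\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:rank}]
We may assume that $\Gamma$ is solvable. Let $D$ be the last infinite term of its derived series, and let $e$ be the order of the finite group $[D,D]$. The centraliser $C$ of $[D,D]$ in $D$ is normal in $\Gamma$, has finite index in $D$, and is nilpotent of class at most two. For $x,y\in C$ we have $[x^e,y]=[x,y]^e=1$. So the quotient of $C$ by its centre is abelian of finite exponent and finite rank, and hence finite. The centre of $C$ is thus an infinite abelian normal subgroup of $\Gamma$, and Theorem \ref{THM:discrete} applies.

Polycyclic groups are solvable of finite rank. Elementary amenable groups of type $FP_\infty$ are finitely generated and virtually solvable of finite rank, by \cite{Kr,KMN}.
\end{proof}

\begin{rem}
By quasi-isometry invariance and Corollary \ref{COR:rank}, the groups of Theorem \ref{THM:main} are not quasi-isometric to any finitely generated solvable group of finite rank. In particular, they have no lattices, since a lattice in a simply connected solvable Lie group is cocompact and polycyclic \cite{Ra}. We do not know whether Problem \ref{PROB} has a negative answer in degree two, or for some $p\in[\frac76,7]$.
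\end{rem}

\end{document}
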